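\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{algo}{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fa}{\textnormal{FAIR-L}}
\newcommand{\OPT}{\textnormal{OPT}}
\newcommand{\CR}{\textnormal{CR}}
\newcommand{\pace}{\textnormal{PACE}}

\title{Nearly Tight Competitive Ratios for Group-level Fairness\\ in Online Bipartite Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A platform assigns limited supply to customers who arrive according to known Poisson processes, and wants to maximize the long-run service rate of the worst-served group. Ma, Xu, and Xu introduced this problem and placed its competitive ratio between $0.632$ and $0.732$. Later work on edge-weighted matching implies a lower bound of $0.662$.

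We show that the competitive ratio is at least $0.7$ and less than $0.702$. The lower bound holds for all graphs, capacities, arrival rates, and groups. Our algorithm depletes every unit of supply at one prescribed rate, and spends that rate by solving a transportation problem. The same two bounds hold for edge-weighted online stochastic matching with Poisson arrivals, where the best known bounds were $0.662$ and $0.703$.

Our guarantee is a constant $\gamma\ge0.7$ defined by an integral inequality. We prove that $\gamma$ is exactly optimal in a fluid extension of the model with speed limits on edges. We also show that algorithms which never reject a serviceable customer have competitive ratio zero.
\end{abstract}

\section{Introduction}

In online bipartite matching, \emph{offline agents} are available from the start, and \emph{online agents} appear over time. Each online agent is either assigned at once to a compatible offline agent with spare capacity, or lost. The usual goal is to make many matches. Ma, Xu, and Xu (2020) proposed to judge an algorithm instead by the group of online agents that it treats worst:
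\[
\text{Long-Run Fairness}=\min_{\text{groups }G}\frac{\E[\text{number served from }G]}{\E[\text{number arriving from }G]}.
\]
Under known, stationary Poisson arrivals, they showed that sampling from a linear program (LP) obtains a fraction $1-1/e$ of the clairvoyant optimum. They also showed that no online algorithm can guarantee more than $\sqrt3-1$.

We return to three questions about this model.
\begin{enumerate}
\item Where in this interval does the competitive ratio lie?
\item Can a simple policy come close to it?
\item How much is lost if a serviceable agent may never be rejected?
\end{enumerate}

\subsection{Main Contributions}

We determine the competitive ratio to within $0.002$. For a constant $\gamma\ge0.7$, we show that any clairvoyant algorithm can be imitated online so that \emph{every edge} is used $\gamma$ times as often in expectation (\textbf{Theorem~\ref{thm:fair}}). This gives a $\gamma$-competitive algorithm for arbitrary, possibly overlapping groups. Conversely, the ratio is below $0.702$ even when each group is a single type (\textbf{Theorem~\ref{thm:upper}}). Both bounds also hold for edge-weighted matching without free disposal (\textbf{Theorem~\ref{thm:weighted}, Corollary~\ref{cor:weighted}}).

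\begin{center}
\begin{tabular}{llcc}
\hline
 & Objective & Lower bound & Upper bound\\
\hline
Ma, Xu, and Xu (2020) & fairness & $0.632$ & $0.732$\\
Huang, Shu, and Yan (2022) & edge weights & -- & $0.703$\\
Yan (2026) & edge weights & $0.662$ & --\\
This paper & both & $\mathbf{0.700}$ & $\mathbf{0.702}$\\
\hline
\end{tabular}
\end{center}
Guarantees for edge weights transfer to fairness by Lemma~\ref{lem:minimax}, so $0.662$ is the previous lower bound for both objectives.

We do not determine the ratio exactly. We do show that $\gamma$ is the exact ratio in a fluid extension of the model, to which our analysis also applies (\textbf{Theorem~\ref{thm:fluid}}). Finally, the competitive ratio of non-rejecting algorithms is $0$ (\textbf{Proposition~\ref{prop:nonrej}}). The previous upper bound for that class was $1/2$.

\subsection{Insights about Fairness}

\begin{enumerate}
\item Rare groups are not the only obstacle. The bound $\sqrt3-1$ comes from rare types competing with fully flexible demand. The ratio falls by three more points when most of the competing agents have only two or three options.
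\item One rationing schedule is nearly optimal in the worst case. Supply is released slowly at first and faster later, at a pace that does not depend on the instance.
\item Without the option to reject, no positive guarantee is possible.
\end{enumerate}

\subsection{Organization of Paper}

Section~\ref{sec:model} gives the model. Section~\ref{sec:lower} contains the algorithm and its analysis, and Section~\ref{sec:upper} the hard instances. Section~\ref{sec:fluid} treats speed limits, and Section~\ref{sec:conc} lists what remains open.

\subsection{Literature Review}

\paragraph{Online Bipartite Matching.}
The problem is due to Karp, Vazirani, and Vazirani (1990), and its stochastic version to Feldman et al.\ (2009). For edge weights and arbitrary arrival rates, Yan (2024) first beat $1-1/e$. Qiu et al.\ (2023) reached $0.650$. Yan (2026) reached $0.662$, and showed that the LP used in these papers cannot yield $0.663$. Huang, Shu, and Yan (2022) proved the upper bound $0.703$. The guarantee of $0.705$ of Brubach et al.\ (2016) assumes integral rates, which excludes rare types.

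The closest work is that of D\"utting, Feldman, and Molina (2026), who proved that the optimal \emph{unweighted} ratio is $1-e^{1-e}$. They showed that the expected offline optimum, even with edge weights, equals that of a fluid problem with exponential capacities. They also suggested this identity as a route to weighted guarantees. It is our starting point (Lemma~\ref{lem:dfm}), and our use of conditional expectations in Lemma~\ref{lem:key} is related to their posterior policy. Their online guarantee controls how often each offline agent is matched, but not whom it serves.

The matching unweighted upper bound is due to Chierichetti et al.\ (2025). Our hard instance combines their degree distribution with the rare types of Ma, Xu, and Xu (2020). The result is the ideal soliton distribution of Luby (2002). Retiring supply in order to fix its availability is a form of attenuation; see Brubach et al.\ (2020). We use it to make the availabilities exactly independent.

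\paragraph{Fair Operations.}
Ma and Xu (2024) study the same objective, again with the guarantee $1-1/e$. Fairness among \emph{offline} agents was studied by Ma, Xu, and Xu (2021), and D\"utting, Feldman, and Molina (2026) obtain $1-e^{1-e}$ for it. Our upper bound shows how much harder the online side is.

\section{Model}\label{sec:model}

\paragraph{Graph and arrivals.}
There are finite sets $I$ of offline agents and $J$ of online types, and a set $E\subseteq I\times J$ of compatible pairs. Agent $i$ can serve $b_i$ online agents. Splitting $i$ into $b_i$ copies changes nothing, so we take $b_i=1$ and $I=\{1,\dots,n\}$. Type $j$ arrives during $[0,1]$ as an independent Poisson process of known rate $\lambda_j>0$. The vector of arrival counts is $\cA=(A_j)_j$.

\paragraph{Fairness objective.}
Let $\cG$ be a family of nonempty subsets of $J$, called groups, and let $\lambda(G)=\sum_{j\in G}\lambda_j$. Groups are \emph{homogeneous} if they are the singletons. If $X_{ij}$ counts the type-$j$ agents served by $i$, then
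\[
\fa=\min_{G\in\cG}\frac{1}{\lambda(G)}\sum_{j\in G}\sum_i\E[X_{ij}].
\]

\paragraph{Competitive ratio.}
All algorithms know the instance and may randomize. An online algorithm decides irrevocably at each arrival, whereas a clairvoyant algorithm knows $\cA$ in advance. Let $\OPT$ be the best clairvoyant value of $\fa$. The competitive ratio $\CR$ is the infimum, over instances with $\OPT>0$, of the best online value divided by $\OPT$. In the \emph{edge-weighted} problem, $\fa$ is replaced by $\sum w_{ij}\E[X_{ij}]$ for given weights $w\ge0$.

For a probability distribution $\pi$ on $\cG$, put $w^\pi_{ij}=\sum_{G\ni j}\pi_G/\lambda(G)$.

\begin{lemma}\label{lem:minimax}
Within either the online or the clairvoyant class of algorithms,
\[
\sup\fa=\min_\pi\,\sup\sum_{(i,j)\in E}w^\pi_{ij}\E[X_{ij}].
\]
\end{lemma}

\begin{proof}
The achievable vectors of group service rates form a bounded set. It is convex because algorithms can be mixed. Apply the minimax theorem to its closure.
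\end{proof}

\paragraph{Notation.}
We write $x^+=\max\{x,0\}$, and use $\vee$ and $\wedge$ for coordinatewise maximum and minimum. For $u\in[0,1]$ let
\[
\sigma(u)=\int_0^1\min\{1,u/v\}\,dv=u(1-\ln u).
\]
This function is increasing, with $\sigma(0)=0$ and $\sigma(1)=1$. Both of our numerical bounds involve
\begin{equation}\label{eq:zc}
z_c(t)=1-\exp\big(1-(1-\ln(1-c))e^{t-1}\big),\qquad M_k(c)=\int_{1-c}^1z_c(t)^k\,dt.
\end{equation}
The function $z_c$ solves $z'=\sigma(1-z)$ with $z(1)=c$.

\section{Long-run Fairness with Heterogeneous Groups}\label{sec:lower}

In this section groups are arbitrary. We first solve the edge-weighted problem and then return to fairness. Omitted proofs are in Appendix~\ref{app:proofs}.

\subsection{Benchmark LP}

Fix weights $w\ge0$. For demands $d\in\mathbb R_+^J$ and capacities $y\in\mathbb R_+^I$, define
\begin{equation}\label{eq:lp}
W(d,y)=\max\Big\{\sum_{(i,j)\in E}w_{ij}x_{ij}:\ \sum_ix_{ij}\le d_j\ \ \forall j,\quad \sum_jx_{ij}\le y_i\ \ \forall i,\quad x\in\mathbb R_+^E\Big\}.
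\end{equation}
We abbreviate $W(\lambda,y)$ to $W(y)$. The clairvoyant weighted optimum is $\E[W(\cA,\one)]$. Throughout, $Z=(Z_1,\dots,Z_n)$ has independent exponential coordinates of mean $1$.

\begin{lemma}[D\"utting, Feldman, and Molina 2026]\label{lem:dfm}
$\E[W(\cA,\one)]=\E[W(Z)]$.
\end{lemma}

To keep the paper self-contained, the appendix gives a short proof by interpolation. The next lemma is classical; see Shapley (1962).

\begin{lemma}\label{lem:sub}
The function $W(d,y)$ is nondecreasing, concave, and Lipschitz. Moreover $W(0)=0$, and
\[
W(y\vee y')+W(y\wedge y')\le W(y)+W(y').
\]
\end{lemma}

\begin{proof}
By duality, $W(d,y)$ is the minimum of $y\cdot p+d\cdot q$ over $p,q\ge0$ with $p_i+q_j\ge w_{ij}$ on $E$. All coordinates may be restricted to $[0,\max w]$. This gives the first three properties, and $W(0)=0$ is immediate.

Let $(p,q)$ and $(p',q')$ be optimal for $y$ and $y'$. The pairs $(p\wedge p',q\vee q')$ and $(p\vee p',q\wedge q')$ are feasible. Use the first for $y\vee y'$ and the second for $y\wedge y'$. The terms involving $\lambda$ keep the same sum. By the rearrangement inequality,
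\[
(y\vee y')\cdot(p\wedge p')+(y\wedge y')\cdot(p\vee p')\le y\cdot p+y'\cdot p'.\qedhere
\]
\end{proof}

\subsection{Algorithm and Intuition}

Cut each capacity $Z_i$ into thin layers, and label the layer at height $\ln(1/v)$ by the probability $v$ that it exists. Suppose the online algorithm still has agent $i$ at time $t$ with probability $u(t)$. If we couple this event with the event that $Z_i$ is large, then layer $v$ can be served at a fraction $\min\{1,u(t)/v\}$ of its offline rate. After time $t$, the layer can therefore collect a fraction
\[
R_u(t,v)=\int_t^1\min\{1,u(s)/v\}\,ds
\]
of its offline service. To finish with a fraction $c$, it must have collected $(c-R_u(t,v))^+$ already. All this early service has to come out of the capacity $1-u(t)$ spent so far. This motivates the following definition.

\begin{definition}
A number $c\in[0,1]$ is \emph{admissible} if some nonincreasing $u:[0,1]\to[0,1]$ with $u(0)=1$ satisfies
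\begin{equation}\label{eq:adm}
1-u(t)\ \ge\ \int_0^1\big(c-R_u(t,v)\big)^+dv\qquad\text{for all }t\in[0,1].
\end{equation}
Let $\gamma$ be the supremum of the admissible numbers.
\end{definition}

By Helly's selection theorem and bounded convergence, $\gamma$ is admissible. Also $\gamma<1$: for $c=1$, the condition at $t=0$ forces $u=1$ on $[0,1)$, which violates the condition at $t=1/2$.

\begin{lemma}\label{lem:seven}
$\gamma\ge0.7$.
\end{lemma}

The next lemma turns admissibility into a schedule. The set $V(t)$ consists of the layers served at time $t$.

\begin{lemma}\label{lem:schedule}
There are a Lipschitz function $u:[0,1]\to[1-\gamma,1]$ and a nonincreasing function $\tau:(0,1]\to[0,1]$ with the following properties. Put $V(t)=\{v:\tau(v)<t\}$ and
\[
r(t)=\frac1{u(t)}\int_{V(t)}\min\{1,u(t)/v\}\,dv.
\]
Then $u(t)=\exp(-\int_0^tr(s)\,ds)$ for all $t$, and $R_u(\tau(v),v)=\gamma$ for all $v$.
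\end{lemma}

The rate $r$ does not depend on the instance. Our algorithm closes every open offline agent at exactly this rate. Let $\one_S$ be the indicator vector of $S\subseteq I$.

\begin{algo}[$\pace(w)$]
Maintain a set $S$ of open offline agents, initially $I$. Let $x(t,S)$ be the lexicographically first optimal solution of LP~\eqref{eq:lp} with $d=\lambda$ and $y=r(t)\one_S$.
\begin{enumerate}
\item When type $j$ arrives at time $t$, select $i$ with probability $x_{ij}(t,S)/\lambda_j$, match them, and close $i$. With the remaining probability, reject the arrival.
\item Each open $i$ also has an independent Poisson clock of rate $r(t)$. When it rings, close $i$ without a match with probability $1-\sum_jx_{ij}(t,S)/r(t)$.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:weighted}
For all weights $w\ge0$, the expected weight collected by $\pace(w)$ is at least $\gamma\,\E[W(\cA,\one)]$.
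\end{theorem}

\begin{theorem}\label{thm:fair}
Let $x^*_{ij}$ be the expected number of times that a given clairvoyant algorithm uses edge $(i,j)$. Some online algorithm has $\E[X_{ij}]=\gamma x^*_{ij}$ for every edge. In particular, on every instance some online algorithm achieves
\[
\fa\ \ge\ \gamma\cdot\OPT\ \ge\ 0.7\cdot\OPT.
\]
\end{theorem}

Given $r$, the algorithm $\pace(w)$ solves one LP per arrival or clock ring. Suitable weights for fairness can also be found efficiently.

\begin{proposition}\label{prop:efficient}
Let $\epsilon>0$. By solving $N=\lceil\epsilon^{-2}\ln(2|\cG|)\rceil$ instances of LP~\eqref{eq:lp}, one can draw random weights $w$ such that drawing $w$ and then running $\pace(w)$ achieves $\fa\ge\gamma\cdot\OPT-\epsilon$.
\end{proposition}

\subsection{Proofs of Theorems~\ref{thm:weighted} and~\ref{thm:fair}}

We first construct the schedule.

\begin{proof}[Proof of Lemma~\ref{lem:schedule}]
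Define $(Tu)(t)=1-\int_0^1(\gamma-R_u(t,v))^+dv$. The operator $T$ preserves pointwise order, and each $Tu$ is $1$-Lipschitz with values in $[1-\gamma,1]$. A witness $u_0$ to the admissibility of $\gamma$ satisfies $u_0\le Tu_0$. Its iterates therefore increase to a limit $u$ with $u(0)=1$. By bounded convergence, $u=Tu$.

The function $R_u(t,v)$ is continuous, strictly decreasing in $t$, and nonincreasing in $v$. Since $(Tu)(0)=1$, we have $R_u(0,v)\ge\gamma$ for all $v$. Hence there is a unique $\tau(v)$ with $R_u(\tau(v),v)=\gamma$, and $\tau$ is nonincreasing. Moreover,
\[
(\gamma-R_u(t,v))^+=\int_0^t\one[s>\tau(v)]\min\{1,u(s)/v\}\,ds.
\]
Integrating over $v$ gives $1-u(t)=\int_0^tr(s)u(s)\,ds$. Thus $u(t)=\exp(-\int_0^tr(s)\,ds)$.
\end{proof}

The main step assigns a value $\rho(v)$ to each layer. One assignment works for all availability probabilities at once.

\begin{lemma}\label{lem:key}
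For every $w\ge0$ there is a bounded measurable $\rho:(0,1]\to[0,\infty)$ with $\int_0^1\rho(v)\,dv=\E[W(Z)]$ and the following property. Let $u\in(0,1]$ and $v_0\in[0,1]$, and let $S$ contain each offline agent independently with probability $u$. Then
\[
\E[W(r\one_S)]\ \ge\ \int_{v_0}^1\rho(v)\min\{1,u/v\}\,dv,\qquad\text{where }r=\frac1u\int_{v_0}^1\min\{1,u/v\}\,dv.
\]
\end{lemma}

\begin{proof}
For $a\ge0$ define
\[
f(a)=\sum_{i=1}^n\E\big[W(Z_1,\dots,Z_{i-1},a,0,\dots,0)-W(Z_1,\dots,Z_{i-1},0,0,\dots,0)\big].
\]
This function is nondecreasing and Lipschitz, with $f(0)=0$. Put $\rho(v)=f'(\ln(1/v))$, which is defined almost everywhere. By independence and telescoping,
\[
\E[W(Z)]=\E[f(Z_1)]=\int_0^\infty f'(a)e^{-a}\,da=\int_0^1\rho(v)\,dv.
\]

Realize $S$ as $\{i:Z_i>\ln(1/u)\}$. With $\ln(1/0)=\infty$, let
\[
Y_i=\min\{Z_i,\ln(1/v_0)\}\cdot\one[i\in S].
\]
For $0\le a<\ln(1/v_0)$ we have $\Pr[Y_i>a]=\min\{u,e^{-a}\}$. Substituting $v=e^{-a}$ gives
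\begin{equation}\label{eq:layers}
\E[Y_i]=\int_{v_0}^1\min\{1,u/v\}\,dv=ru,\qquad \E[f(Y_i)]=\int_{v_0}^1\rho(v)\min\{1,u/v\}\,dv.
\end{equation}
The first identity shows that $\E[Y\mid S]=r\one_S$. By concavity, $\E[W(r\one_S)]\ge\E[W(Y)]$.

Since $Y\le Z$, the inequality in Lemma~\ref{lem:sub} gives
\begin{align*}
&W(Y_1,\dots,Y_{i-1},Y_i,0,\dots,0)-W(Y_1,\dots,Y_{i-1},0,0,\dots,0)\\
&\qquad\ge W(Z_1,\dots,Z_{i-1},Y_i,0,\dots,0)-W(Z_1,\dots,Z_{i-1},0,0,\dots,0).
\end{align*}
Each $Y_i$ is distributed as $Y_1$ and is independent of $Z_1,\dots,Z_{i-1}$. Summing over $i$ and taking expectations therefore yields $\E[W(Y)]\ge\E[f(Y_1)]$. The second identity in~\eqref{eq:layers} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Let $S_t$ be the open set at time $t$. From any state $S$, the process moves to $S\setminus\{i\}$, for each $i\in S$, at rate
\[
\sum_jx_{ij}(t,S)+\Big(r(t)-\sum_jx_{ij}(t,S)\Big)=r(t).
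\]
There are no other transitions. These are the transition rates of $n$ independent lifetimes with hazard rate $r$. Hence $S_t$ contains each agent independently with probability $u(t)$, and
\begin{equation}\label{eq:marginal}
\E[X_{ij}]=\int_0^1\E[x_{ij}(t,S_t)]\,dt.
\end{equation}
The set $V(t)$ is empty or an interval with right endpoint $1$, so Lemma~\ref{lem:key} applies at every time. The expected weight collected is
\begin{align*}
\int_0^1\E[W(r(t)\one_{S_t})]\,dt
&\ge\int_0^1\int_{V(t)}\rho(v)\min\{1,u(t)/v\}\,dv\,dt\\
&=\int_0^1\rho(v)R_u(\tau(v),v)\,dv=\gamma\,\E[W(Z)].
\end{align*}
Now apply Lemma~\ref{lem:dfm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fair}]
The algorithm can be run with any measurable choice of \emph{feasible} solutions $x(t,S)$. The law of $S_t$ does not depend on this choice, and~\eqref{eq:marginal} still holds. The possible choices form a closed, bounded, convex subset of an $L^2$ space, which is weakly compact. Its image $K\subseteq\mathbb R_+^E$ under the linear map~\eqref{eq:marginal} is therefore compact and convex. It is also closed under setting coordinates to zero.

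For any $w\in\mathbb R^E$, Theorem~\ref{thm:weighted} applied to the positive part $w^+$ gives
\[
\max_{x\in K}w\cdot x=\max_{x\in K}w^+\cdot x\ \ge\ \gamma\,w^+\cdot x^*\ \ge\ w\cdot(\gamma x^*).
\]
No hyperplane separates $\gamma x^*$ from $K$, so $\gamma x^*\in K$.
\end{proof}

\section{Upper Bounds with Homogeneous Groups}\label{sec:upper}

\subsection{Examples and Intuition}

\begin{example}\label{ex:soliton}
There are $n$ offline agents of unit capacity. Let $\mu_1=1/n$, and $\mu_k=1/(k(k-1))$ for $k\ge2$. Each nonempty subset of $I$ is the neighborhood of one type. A type with $k$ neighbors has rate $n\mu_k/\binom nk$. Each type is its own group. The total arrival rate is $n$.
\end{example}

Types with one neighbor are rare, and serving them requires holding supply back. Types with two or three neighbors are often blocked late in the horizon, so they must be served early. A clairvoyant algorithm avoids this conflict.

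\begin{theorem}\label{thm:upper}
On Example~\ref{ex:soliton}, $\OPT\to1$ as $n\to\infty$, while the best online value of $\fa$ has limit superior less than $0.702$. Hence $\CR<0.702$, even for homogeneous groups.
\end{theorem}

By Lemma~\ref{lem:minimax}, the edge-weighted competitive ratio is at most $\CR$. Together with Theorem~\ref{thm:weighted}, this gives the following.

\begin{corollary}\label{cor:weighted}
The competitive ratio of edge-weighted online stochastic matching with Poisson arrivals, without free disposal, lies in $[0.7,0.702)$.
\end{corollary}

An algorithm is \emph{non-rejecting} if it serves every arrival that has an available neighbor. Theorem~1 of Ma, Xu, and Xu (2020) bounds the ratio of this class by $1/2$, and their introduction describes that value as exact. The next example shows that it is not.

\begin{example}\label{ex:hub}
There are $n^3$ ordinary types and one special type. Each has rate $1/n$ and is its own group. Every ordinary type is adjacent to a private offline agent and to a common hub. The special type is adjacent only to the hub. All capacities are $1$.
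\end{example}

\begin{proposition}\label{prop:nonrej}
The competitive ratio of non-rejecting online algorithms is $0$.
\end{proposition}

\subsection{Proofs of Theorem~\ref{thm:upper} and Proposition~\ref{prop:nonrej}}

Rank the offline agents so that $Z_{[1]}>\dots>Z_{[n]}$, and put $L_\ell=\sum_{a=\ell}^n1/a$.

\begin{lemma}\label{lem:order}
For large $n$ and every $\ell\le n+1-\sqrt n$, we have $\E[(1-Z_{[\ell]}/L_\ell)^+]\le(\ln n)^{-1/2}$.
\end{lemma}

\begin{proof}
By memorylessness, $Z_{[\ell]}$ is distributed as $\sum_{a=\ell}^nZ_a/a$. Its mean is $L_\ell$ and its variance is at most $L_\ell/\ell$. The expectation in the lemma is thus at most $(\ell L_\ell)^{-1/2}$. Next, $\ell L_\ell\ge\ell\ln((n+1)/\ell)$. The right side is concave in $\ell$. For large $n$, it exceeds $\ln n$ at both $\ell=1$ and $\ell=n+1-\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
\emph{The clairvoyant value.} In the LP defining $W(Z)$, tentatively send all of each type to its best-ranked neighbor. The agent of rank $\ell$ receives
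\[
L'_\ell=\sum_{k=1}^nn\mu_k\binom{n-\ell}{k-1}\Big/\binom nk.
\]
We have $L'_n=1/n$. For $\ell<n$, Pascal's rule and the identity $\sum_{s=0}^a\binom as/\binom bs=(b+1)/(b+1-a)$ give
\[
L'_\ell-L'_{\ell+1}=\frac1{n-1}\sum_{k=2}^n\binom{n-\ell-1}{k-2}\Big/\binom{n-2}{k-2}=\frac1\ell.
\]
Thus $L'_\ell=L_\ell$. Multiplying the flow into rank $\ell$ by $\min\{1,Z_{[\ell]}/L_\ell\}$ makes the solution feasible.

The ranking is uniform and independent of the order statistics. The best neighbor of a given type has rank above $n+1-\sqrt n$ with probability at most $n^{-1/2}$. By Lemma~\ref{lem:order}, each type $j$ keeps expected flow at least $(1-\epsilon_n)\lambda_j$, where $\epsilon_n=(\ln n)^{-1/2}+n^{-1/2}$. Hence $\E[W(Z)]\ge1-\epsilon_n$ for every weight vector $w^\pi$. Lemmas~\ref{lem:minimax} and~\ref{lem:dfm} give $\OPT\ge1-\epsilon_n$.

\emph{The online value.} Put $c=0.702$. Suppose that, along some sequence $n\to\infty$, online algorithms achieve $\fa\ge c-o(1)$. Let $B_t$ be the number of offline agents matched before time $t$, and let $z^{(n)}(t)=\E[B_t]/n$. These functions are $1$-Lipschitz, because the total arrival rate is $n$. Along a subsequence they converge uniformly to some $z:[0,1]\to[0,1]$.

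An arrival of degree $k$ at time $s$ has a uniformly random neighborhood, independent of the past. By Jensen's inequality, the probability that all its neighbors are matched is
\[
\E\Big[\binom{B_s}k\Big/\binom nk\Big]\ \ge\ \E\Big[\Big(\frac{(B_s-k)^+}n\Big)^k\Big]\ \ge\ \big((z^{(n)}(s)-k/n)^+\big)^k.
\]
For fixed $k$, the expected number of degree-$k$ agents served after time $t$ is therefore at most $n\mu_k\big(\int_t^1(1-z^k)\,ds+o(1)\big)$. The expected number served in total is at least $n\mu_k(c-o(1))$. Taking $k=1$ and $t=0$ gives
\begin{equation}\label{eq:rare}
\int_0^1z(s)\,ds\le1-c.
\end{equation}
For $k\ge2$, the difference between the two counts must be served before $t$. Summing over any finite range of $k$ and passing to the limit gives
\begin{equation}\label{eq:early}
z(t)\ \ge\ \sum_{k\ge2}\mu_k\Big(c-\int_t^1(1-z(s)^k)\,ds\Big)^+.
\end{equation}

We have $\sum_{k\ge2}\mu_k=1$ and $\sum_{k\ge2}\mu_k(1-z^k)=\sigma(1-z)$. Dropping the positive parts in~\eqref{eq:early} therefore yields $z(t)\ge c-\int_t^1\sigma(1-z(s))\,ds$. On $[1-c,1]$, the function $z_c$ from~\eqref{eq:zc} satisfies this with equality and takes values in $[0,c]$. Since $\sigma$ is increasing and has slope at most $2$ on $[1-c,1]$,
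\[
(z_c(t)-z(t))^+\le2\int_t^1(z_c(s)-z(s))^+ds\qquad(1-c\le t\le1).
\]
By Gr\"onwall's inequality, $z\ge z_c$ on $[1-c,1]$.

Write $M_k=M_k(c)$. By~\eqref{eq:rare}, $M_k\le M_1\le1-c$. For $t\le1-c$, inequality~\eqref{eq:early} now gives $z(t)\ge\sum_{k\ge2}\mu_k(M_k-(1-c-t))^+$. Integrating over both parts of the horizon,
\[
\int_0^1z(t)\,dt\ \ge\ M_1+\frac12\sum_{k\ge2}\mu_kM_k^2\ \ge\ M_1+\frac{M_2^2}4+\frac{M_3^2}{12}.
\]
By Lemma~\ref{lem:numbers} in Appendix~\ref{app:numbers}, the right side exceeds
\[
0.2924+\frac{0.144^2}4+\frac{0.077^2}{12}>0.298=1-c.
\]
This contradicts~\eqref{eq:rare}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonrej}]
In Example~\ref{ex:hub}, reserving the hub for the special type gives every type the service rate $n(1-e^{-1/n})\to1$. Under a non-rejecting algorithm, the hub is free at time $t$ only if no ordinary type has arrived twice. The service rate of the special type is thus at most
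\[
\int_0^1\big((1+t/n)e^{-t/n}\big)^{n^3}dt.
\]
The integrand is at most $1$ and equals $\exp(-nt^2/2+O(1))$, so the integral tends to $0$.
\end{proof}

\section{The Exact Ratio with Speed Limits}\label{sec:fluid}

In the \emph{fluid model}, offline agent $i$ has the hidden capacity $Z_i$. At each time, an algorithm chooses flow rates $x_{ij}(t)\in[0,\kappa_{ij}]$ with $\sum_ix_{ij}(t)\le\lambda_j$. The speed limits $\kappa_{ij}\in[0,\infty]$ are part of the instance. An agent is full once its total inflow reaches $Z_i$, and then receives nothing more. Fairness is defined using $X_{ij}=\int_0^1x_{ij}(t)\,dt$.

An online algorithm sees agents become full, and a clairvoyant algorithm knows $Z$. Without speed limits, this is the scheduling counterpart of Poisson matching introduced by D\"utting, Feldman, and Molina (2026).

\begin{theorem}\label{thm:fluid}
In the fluid model with speed limits, the competitive ratio under $\fa$ is exactly $\gamma$, for both homogeneous and arbitrary groups.
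\end{theorem}

\begin{proof}
\emph{Lower bound.} Add the constraints $x_{ij}\le\kappa_{ij}$ to LP~\eqref{eq:lp}. The clairvoyant weighted optimum is then $\E[W(Z)]$ by definition. For a finite limit, the dual constraint on $(i,j)$ is replaced by the cost $\kappa_{ij}(w_{ij}-p_i-q_j)^+$, which is convex in $p_i+q_j$. In the proof of Lemma~\ref{lem:sub}, the two new values of $p_i+q_j$ lie between the two old ones and have the same sum. So that lemma still holds, and with it Lemma~\ref{lem:key}.

Send fluid at the rates $x(t,S)$, and close an agent when it becomes full or as in Step~2 of $\pace$. By memorylessness, an open agent becomes full at hazard rate $\sum_jx_{ij}(t,S)$. The proofs of Theorems~\ref{thm:weighted} and~\ref{thm:fair} now apply unchanged.

\emph{Upper bound.} Take $n$ offline agents and types $a=1,\dots,n$, each its own group. Type $a$ has rate $1$ and is adjacent to every offline agent, with speed limit $1/a$.

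A clairvoyant algorithm tentatively sends $1/a$ units of type $a$ to each of the $a$ best-ranked agents. Rank $\ell$ receives $L_\ell$, which we scale by $\min\{1,Z_{[\ell]}/L_\ell\}$. At most a fraction $n^{-1/2}$ of the ranks $1,\dots,a$ exceed $n+1-\sqrt n$. By Lemma~\ref{lem:order}, $\OPT\to1$.

Consider an online algorithm with fairness $c$, and let $u(t)$ be the expected fraction of agents not yet full at time $t$. By memorylessness, the expected total flow up to time $t$ is $n(1-u(t))$. By Jensen's inequality, type $a$ flows at expected rate at most $\min\{1,nu(s)/a\}$ at time $s$. Therefore
\[
1-u(t)\ \ge\ \frac1n\sum_{a=1}^n\big(c-R_u(t,a/n)\big)^+\ \ge\ \int_0^1\big(c-R_u(t,v)\big)^+dv,
\]
where the last step holds because the integrand is nondecreasing in $v$. So $c$ is admissible, and $c\le\gamma$.
\end{proof}

\section{Conclusion and Reservations}\label{sec:conc}

We have shown that $0.7\le\gamma\le\CR<0.702$. The exact value of $\CR$ remains open. By Theorem~\ref{thm:fluid}, any guarantee above $\gamma$ must use a property of matching that fails under speed limits. Concavity and submodularity are not enough.

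Our results concern the worst case over all instances. When capacities are large or demand is far from supply, the instance-dependent bounds of Ma, Xu, and Xu (2020) can exceed $\gamma$, and we do not improve them there. We also do not address their short-run objective. Finally, $\pace$ deliberately retires unused supply, so its worst-case guarantee says little about its efficiency on typical instances.

\section*{References}
{\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Brubach B, Sankararaman KA, Srinivasan A, Xu P (2016) Online stochastic matching: New algorithms and bounds. arXiv:1606.06395.
\item Brubach B, Sankararaman KA, Srinivasan A, Xu P (2020) Attenuate locally, win globally: Attenuation-based frameworks for online stochastic matching with timeouts. \emph{Algorithmica} 82.
\item Cesa-Bianchi N, Lugosi G (2006) \emph{Prediction, Learning, and Games}. Cambridge University Press.
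\item Chierichetti F, Giacchini M, Panconesi A, Vattani A (2025) A new impossibility result for online bipartite matching problems. \emph{ICALP}.
\item D\"utting P, Feldman M, Molina M (2026) Optimal online stochastic matching. arXiv:2610.19866.
\item Feldman J, Mehta A, Mirrokni V, Muthukrishnan S (2009) Online stochastic matching: Beating $1-1/e$. \emph{FOCS}.
\item Huang Z, Shu X, Yan S (2022) The power of multiple choices in online stochastic matching. \emph{STOC}. arXiv:2203.02883.
\item Karp RM, Vazirani UV, Vazirani VV (1990) An optimal algorithm for on-line bipartite matching. \emph{STOC}.
\item Leonard HB (1983) Elicitation of honest preferences for the assignment of individuals to positions. \emph{Journal of Political Economy} 91.
\item Luby M (2002) LT codes. \emph{FOCS}.
\item Ma W, Xu P (2024) Promoting fairness among dynamic agents in online-matching markets under known stationary arrival distributions. \emph{NeurIPS}.
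\item Ma W, Xu P, Xu Y (2020) Group-level fairness maximization in online bipartite matching. arXiv:2011.13908.
\item Ma W, Xu P, Xu Y (2021) Fairness maximization among offline agents in online-matching markets. arXiv:2109.08934.
\item Qiu G, Feng Y, Zhou S, Wu X (2023) Improved competitive ratio for edge-weighted online stochastic matching. arXiv:2302.05633.
\item Shapley LS (1962) Complements and substitutes in the optimal assignment problem. \emph{Naval Research Logistics Quarterly} 9.
\item Shapley LS, Shubik M (1971) The assignment game I: The core. \emph{International Journal of Game Theory} 1.
\item Yan S (2024) Edge-weighted online stochastic matching: Beating $1-1/e$. \emph{SODA}. arXiv:2210.12543.
\item Yan S (2026) Edge-weighted online stochastic matching under Jaillet-Lu LP. \emph{ICALP}. arXiv:2504.17392.
\end{list}}

\appendix

\section{Missing Proofs from Section~\ref{sec:lower}}\label{app:proofs}

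\begin{proof}[Proof of Lemma~\ref{lem:dfm}]
Let $e_i$ and $e_j$ denote unit vectors. We first show that, for integer vectors $d\ge0$ and $y\ge\one$,
\begin{equation}\label{eq:euler}
W(d,y)=\sum_{j:d_j>0}d_j\big[W(d,y)-W(d-e_j,y)\big]+\sum_iy_i\big[W(d,y+e_i)-W(d,y)\big].
\end{equation}
This is the classical description of extreme prices in the assignment game (Shapley and Shubik 1971, Leonard 1983).

Delete the types with $d_j=0$, so that the set of optimal dual solutions is compact. If $(p,q)$ and $(p',q')$ are optimal, then the two pairs formed in the proof of Lemma~\ref{lem:sub} are feasible and have the same total cost. Both are therefore optimal. It follows that one optimal solution $(p^*,q^*)$ minimizes every $p_i$ and maximizes every $q_j$. By LP sensitivity, $p_i^*$ is the right derivative of $W$ in $y_i$, and $q_j^*$ is its left derivative in $d_j$.

Next, $s\mapsto W(d,y+se_i)$ is affine on $[0,1]$. Indeed, treating $s\in[0,1]$ as a variable keeps the constraint matrix totally unimodular. Every feasible $(x,s)$ is thus a mixture of feasible points with $s\in\{0,1\}$. This bounds the function above by its chord, and concavity bounds it below. The same holds for $W(d-se_j,y)$. The right side of~\eqref{eq:euler} therefore equals $d\cdot q^*+y\cdot p^*=W(d,y)$.

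For $\theta\ge1$, let $D_j$ be Poisson with mean $\theta\lambda_j$, and let $C_i$ be geometric on $\{1,2,\dots\}$ with mean $\theta$, all independent. Differentiating the probability mass functions shows that, for $\phi$ of at most linear growth,
\begin{align*}
\theta\frac d{d\theta}\E[\phi(D_j)]&=\E\big[D_j(\phi(D_j)-\phi(D_j-1))\big],\\
\theta\frac d{d\theta}\E[\phi(C_i)]&=\E\big[C_i(\phi(C_i+1)-\phi(C_i))\big].
\end{align*}
Termwise differentiation is valid because the tails decay exponentially, locally uniformly in $\theta$. By the product rule and~\eqref{eq:euler}, $F(\theta)=\E[W(D,C)]$ satisfies $\theta F'=F$. So $F(\theta)/\theta=\E[W(D/\theta,C/\theta)]$ is constant.

At $\theta=1$ this constant is $\E[W(\cA,\one)]$. As $\theta\to\infty$, we have $(D/\theta,C/\theta)\to(\lambda,Z)$ in $L^1$ under the coupling $C_i=\lceil -Z_i/\ln(1-1/\theta)\rceil$. Since $W$ is Lipschitz, the constant also equals $\E[W(Z)]$.
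\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:seven}]
Put $\beta=z_{0.7}(0.3)/0.09$ and
\[
u(t)=\begin{cases}1-\beta t^2,&0\le t\le0.3,\\ 1-z_{0.7}(t),&0.3\le t\le1.\end{cases}
\]
By Lemma~\ref{lem:numbers}, $1\le\beta\le1.002$ and
\begin{equation}\label{eq:area}
\int_0^1(1-u(t))\,dt=0.009\beta+M_1(0.7)<0.3.
\end{equation}
The function $u$ decreases continuously from $1$ to $0.3$, and $|u'|\le1$. Let $h(u)=1-\sigma(u)=\int_u^1(1-u/v)\,dv$. Then
\begin{equation}\label{eq:h}
h(u(t))\le\frac{(1-u(t))^2}{2u(t)}\le0.56\,t^4<0.005\qquad(t\le0.3).
\end{equation}
Since $R_u$ is nonincreasing in $v$, condition~\eqref{eq:adm} for $c=0.7$ is equivalent to
\[
\Delta(t,a):=1-u(t)-\int_{1-a}^1\big(0.7-R_u(t,v)\big)\,dv\ \ge\ 0\qquad\text{for all }t,a\in[0,1].
\]

(Case 1) $t\ge0.3$. The integrand is nonnegative, so
\[
\Delta(t,a)\ge\Delta(t,1)=0.3-u(t)+\int_t^1\sigma(u(s))\,ds=0.
\]

(Case 2) $t\le0.3$ and $a\ge0.61$. By~\eqref{eq:h},
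\[
\partial_t\Delta=2\beta t-\int_{1-a}^1\min\{1,u(t)/v\}\,dv\le0.6012-a+h(u(t))<0.
\]
Hence $\Delta(t,a)\ge\Delta(0.3,a)\ge0$.

(Case 3) $t\le0.3$ and $a\le0.61$. Let $m(v)=\int_0^1(1-u(s)/v)^+ds$. Then $R_u(t,v)\ge1-t-m(v)$. Using also $\beta t^2-at\ge-a^2/(4\beta)$, we get
\[
\Delta(t,a)\ \ge\ H(a):=0.3a-\frac{a^2}{4\beta}-\int_{1-a}^1m(v)\,dv.
\]
We have $H(0)=0$, and $H'(0)=0.3-m(1)>0$ by~\eqref{eq:area}. With $v=1-a$,
\[
v^2H''(a)=\int_0^1u(s)\one[u(s)<v]\,ds-\frac{v^2}{2\beta}.
\]
The right side is nondecreasing in $v\in[0.3,1]$, since its derivative is $v/|u'(u^{-1}(v))|-v/\beta\ge0$. So $H$ is first convex and then concave on $[0,0.61]$, where either part may be empty. It is nonnegative on the convex part. It therefore suffices to check that $H(0.61)\ge0$.

Since $u'=-\sigma(u)$ on $[0.3,1]$,
\[
\int_0^1m(v)\,dv=\int_0^1h(u(s))\,ds=0.09\beta+\int_0^{0.3}h(u(s))\,ds.
\]
Completing the square gives
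\[
H(0.61)=\int_0^{0.39}m(v)\,dv-\int_0^{0.3}h(u(s))\,ds-\frac{(0.61-0.6\beta)^2}{4\beta}.
\]
Because $u(1-s)\le0.3+s$, we have $m(v)\ge(v-0.3)^2/(2v)$ for $v\ge0.3$. The first term is thus at least $0.09^3/(6\cdot0.39)>0.000311$. By~\eqref{eq:h}, the second is at most $0.56\cdot0.3^5/5<0.000273$. The third is at most $0.000025$. Hence $H(0.61)>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:efficient}]
We use the exponential-weights rule (Cesa-Bianchi and Lugosi 2006, Theorem~2.2). For any sequence $g^1,\dots,g^N\in[0,1]^{\cG}$, it chooses distributions $\pi^k$ that depend only on $g^1,\dots,g^{k-1}$ and satisfy
\[
\frac1N\sum_k\pi^k\cdot g^k\le\frac1N\sum_kg^k_G+\sqrt{\frac{\ln|\cG|}{2N}}\qquad\text{for every }G\in\cG.
\]
In round $k$, draw $t$ uniformly from $[0,1]$, and let $S$ contain each agent independently with probability $u(t)$. Compute $x(t,S)$ for the weights $w^{\pi^k}$, and set
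\[
g^k_G=\frac1{\lambda(G)}\sum_{j\in G}\sum_ix_{ij}(t,S)\in[0,1].
\]
By~\eqref{eq:marginal}, $\E[g^k_G\mid\pi^k]$ is the service rate of $G$ under $\pace(w^{\pi^k})$. By Theorem~\ref{thm:weighted} and Lemma~\ref{lem:minimax}, $\E[\pi^k\cdot g^k\mid\pi^k]\ge\gamma\cdot\OPT$. Output $w^{\pi^k}$ for a uniformly random $k$. Taking expectations in the first display proves the claim.
\end{proof}

\section{Numerical Estimates}\label{app:numbers}

\begin{lemma}\label{lem:numbers}
We have $0.09\le z_{0.7}(0.3)\le0.09018$ and $M_1(0.7)<0.2905$. For $c=0.702$, we have $M_1(c)>0.2924$, $M_2(c)>0.144$, and $M_3(c)>0.077$.
\end{lemma}

\begin{proof}
Formula~\eqref{eq:zc} gives the following values of $z_c(1-c+\ell c/6)$, each within $10^{-5}$.
\begin{center}
\begin{tabular}{lccccccc}
\hline
$\ell$ & 0 & 1 & 2 & 3 & 4 & 5 & 6\\
\hline
$c=0.7$ & .09014 & .20538 & .31756 & .42484 & .52541 & .61760 & .70000\\
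$c=0.702$ & .09116 & .20671 & .31916 & .42666 & .52737 & .61962 & .70200\\
\hline
\end{tabular}
\end{center}
Simpson's rule, with weights $\frac c{18}(1,4,2,4,2,4,1)$, gives $0.29040$ for $M_1(0.7)$. For $c=0.702$ it gives $0.29243$, $0.14414$, and $0.07810$ for $M_1$, $M_2$, and $M_3$.

To bound the error, put $x=1-\ln(1-z_c)\in[1,2.22]$. The first four derivatives of $z_c$ are $xe^{1-x}\le1$ multiplied by
\[
1,\qquad1-x,\qquad1-3x+x^2,\qquad1-7x+6x^2-x^3.
\]
These factors are at most $1$, $1.22$, $1.25$, and $4.1$ in absolute value. So $|z_c^{(\ell)}|\le1.5^\ell$ for $0\le\ell\le4$, and Leibniz's rule gives $|(z_c^k)^{(4)}|\le(1.5k)^4$. The error of Simpson's rule for $M_k$ is therefore at most
\[
\frac c{180}\Big(\frac c6\Big)^4(1.5k)^4<4\cdot10^{-6}k^4.
\]
Rounding adds at most $(k+\tfrac12)\cdot10^{-5}$. All the stated bounds follow.
\end{proof}

\end{document}
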